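\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Zhat}{\widehat{\mathbb Z}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rec}{rec}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{Polylogarithmic bounds in Serre's open image theorem over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

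\begin{abstract}
Let $E$ be a non-CM elliptic curve over a number field $K$ of degree $d$. We show that the index of its adelic Galois image is at most $C(\log M)^A$, where $M$ is the product of the primes dividing $6$, the discriminant of $K$ or the norm of the conductor of $E$. The constants are effective and depend only on $d$; the height of $E$ plays no role. The analytic input is the recently established zero-free half-plane for Dedekind zeta functions. The bound appears to be new even under the generalized Riemann hypothesis.
\end{abstract}
\maketitle

\section{Introduction}

Let $K\subseteq\Qbar$ be a number field of degree $d$, and let $E/K$ be an elliptic curve with no complex multiplication over $\Qbar$. The torsion points of $E$ give a representation
\[
\rho_E\colon \Gal_K\to \GL_2(\Zhat),
\]
and Serre \cite{Ser72} proved that its image has finite index. He asked whether the primes $\ell$ modulo which $\rho_E$ fails to be surjective are bounded in terms of $K$. One expects more, namely that the index itself is bounded in terms of $d$.

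We do not settle this question. We prove that the index is at most a power of the logarithm of the conductor and the discriminant, uniformly over all fields of degree $d$.

\subsection*{Notation}
Let $M$ be the product of the primes that divide $6\Delta_KN_E$, where $\Delta_K$ is the discriminant of $K$ and $N_E$ is the norm of the conductor of $E$. We write $\rho_\ell$ for the representation of $\Gal_K$ on $V_\ell(E)$. The valuation $v$ of $\CC_\ell$ is normalized by $v(\ell)=1$. For real $\nu>0$, the congruence $a\equiv b\pmod{\ell^\nu}$ means $v(a-b)\geq\nu$. A \emph{Frobenius element at $q$} is an arithmetic Frobenius in $\Gal_\QQ$ for some place of $\Qbar$ over $q$.

\subsection{Results}

\begin{thm}\label{T:main}
For each $d\geq1$ there are effectively computable constants $A$ and $C$ such that, for every number field $K$ of degree $d$ and every non-CM elliptic curve $E/K$,
\[
[\GL_2(\Zhat):\rho_E(\Gal_K)]\leq C(\log M)^A.
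\]
Moreover, $\rho_E(\Gal_K)$ contains the kernel of $\SL_2(\Zhat)\to\SL_2(\ZZ/n\ZZ)$ for some $n\leq C(\log M)^A$.
\end{thm}

A cyclic $K$-isogeny of degree $n$ forces the index to be at least $n$, so we obtain the following.

\begin{cor}
The degree of any cyclic $K$-isogeny of $E$ is at most $C(\log M)^A$. So is the product of the primes $\ell$ for which the mod $\ell$ image of $\Gal_K$ does not contain $\SL_2(\FF_\ell)$.
\end{cor}

No fields or curves are excluded. In particular, the corollary applies to $\QQ$-curves and to fields containing the Hilbert class field of an imaginary quadratic field.

We use one recent result. OpenAI \cite{OAI} obtained the zero-free half-plane $\operatorname{Re}s>7/8$ for Dirichlet $L$-functions and for finite order Hecke $L$-functions of $\QQ(\sqrt{-3})$. The method has since been extended to all number fields.

\begin{thm}[Liu {\cite[Theorem 17.1]{Liu}}; see also Thorner \cite{Tho}]\label{T:zero}
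There is an explicit absolute constant $\beta<1$ such that no Dedekind zeta function has a zero with $\operatorname{Re}s>\beta$.
\end{thm}

Throughout, we fix a real number $\kappa>1/(1-\beta)$. Under the generalized Riemann hypothesis (GRH) any $\kappa>2$ will do.

\subsection{Earlier bounds}

For $K=\QQ$, Kraus \cite{Kra} and Cojocaru \cite{Coj} bounded the largest non-surjective prime by roughly $N_E$, and Zywina \cite{Zyw15} obtained $\max\{37,N_E^{1/2}\}$ for curves with no multiplicative reduction. For the index, \cite{Zyw11} gives a bound of the shape $M^{O(\omega(M))}$, where $\omega$ counts prime factors; see also Furio \cite{Fur}.

Under GRH, Serre \cite{Ser81} bounded the non-surjective primes over $\QQ$ by $(\log N_E)^{1+o(1)}$. This was sharpened by Larson and Vaintrob \cite{LV1} and made explicit by Mayle and Wang \cite{MaW}. Larson and Vaintrob also treat number fields and the product of the non-surjective primes. Their constants depend on $K$, and they do not bound the index. Substituting Theorem~\ref{T:zero} for GRH in these arguments is straightforward. What Theorem~\ref{T:main} adds is the control of the full adelic image and the uniformity in $K$.

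Bounds in terms of the height $h$ of $E$ go back to Masser and W\"ustholz \cite{MW}. Lombardo \cite{Lom} bounded the index polynomially in $d$ and $h$, and over $\QQ$ Bisatt, Furio and Lombardo \cite{BFL} reach $h^{2+\epsilon}$. These do not give Theorem~\ref{T:main}, since the known bounds for $h$ are exponential in $\log M$.

Turcas \cite{Tur} has shown that the weak Bombieri--Lang conjecture implies an ineffective bound on the index depending only on $d$. He also reports \cite[\S1.4]{Tur} an announcement by Alp\"oge, with proofs omitted, of that conjecture and of a positive answer to Serre's question. If confirmed, this would supersede the size of our bound. We make no use of it.

\subsection{The method}

We measure the failure of surjectivity by a single integer $D$, defined by traces of commutators (\S\ref{S:D}), and show in \S\ref{S:level} that $D$ controls the index. We then bound the prime powers in $D$ by showing that they essentially divide non-zero integers built from Frobenius elements at small primes. Such primes are found in \S\ref{S:primes} by the Faltings--Serre device, as in \cite{LV1,MaW}.

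For images of dihedral type we follow Serre and use a quadratic character. For reducible images, Momose \cite{Mom} and Larson and Vaintrob \cite{LV2} use the class group and the units of $K$, which is the source of the dependence on $K$. We instead transfer the character to $\QQ$, as in the work of Faltings \cite{Fal} and of Banwait and Derickx \cite{BD}. The resulting relation between Frobenius eigenvalues can hold identically, for instance for $\QQ$-curves. To prevent this we first descend to the field of moduli of the isogeny class of $E$, using the projective representation familiar from the theory of $\QQ$-curves \cite{Rib92}. High powers of $\ell$ are handled by an approximate form of Tate's theorem on $\CC_\ell$-periods (\S\ref{S:lambda}).

\section{Small primes}\label{S:primes}

Given $x\geq2$, give each prime $q\leq x$ the \emph{weight} $\log q\cdot\log(x/q)$. By Chebyshev's bound, the total weight of these primes is at most $2x$. In this section $M'$ is a positive multiple of $6$.

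\begin{lemma}\label{L:cheb}
There is an effective constant $c$, depending only on $\kappa$, with the following property. Let $F/\QQ$ be Galois of degree $n$ and unramified outside $M'$, and let $g\in\Gal(F/\QQ)$. If $x\geq c(n\log(nM'))^\kappa$, then the primes $q\leq x$ with $q\nmid M'$ and Frobenius conjugate to $g$ have total weight at least $x/(2n)$.
\end{lemma}
\begin{proof}
Let $o$ be the order of $g$, and let $F_0$ be its fixed field. We have $\zeta_F(s)=\prod_\eta L(s,\eta)$, where $\eta$ runs over the characters of $\langle g\rangle$. The factors are holomorphic away from $s=1$, so none vanishes for $\operatorname{Re}s>\beta$. Put $\beta'=1-1/\kappa>\beta\geq1/2$. We have $\log|\Delta_F|\leq n\log(nM')$ by \cite[Proposition 6]{Ser81}. The usual expansion of $L'/L$ over nearby zeros \cite[\S5]{LO} and the conductor-discriminant formula then give
\[
\sum_\eta\Big|\frac{L'}{L}(\beta'+it,\eta)\Big|\ll n\log\big(nM'(|t|+2)\big).
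\]
Integrate $-o^{-1}\sum_\eta\overline{\eta}(g)(L'/L)(s,\eta)$ against $x^s/s^2$ and move the contour to $\operatorname{Re}s=\beta'$. The prime ideal powers of $F_0$ whose norm is not prime, or is not coprime to $M'$, contribute $\ll(n/o)(x^{1/2}+\log M'\log^2x)$. Therefore
\[
\sum_{\mathfrak q}\log N\mathfrak q\cdot\log(x/N\mathfrak q)=\frac xo+O\Big(\frac no\,x^{\beta'}\log(nM')\Big),
\]
where $\mathfrak q\nmid M'$ runs over the degree one primes of $F_0$ of norm at most $x$ with Frobenius $g$. For large $c$ this is at least $x/(2o)$. Each rational prime lies below at most $n/o$ of the $\mathfrak q$.
\end{proof}

\begin{prop}\label{P:FS}
Let $\varrho\colon\Gal_\QQ\to\GL_a(\QQ_2)$ be continuous and let $F/\QQ$ be Galois of degree $n$, both unramified outside $M'$. Let $f$ be a polynomial of degree at most $b$ in the matrix entries that is not identically zero on $\varrho(\Gal_F)$. There is an effective $c=c(a,b,\kappa)$ such that, for $x\geq c(n\log(nM'))^\kappa$, the primes $q\leq x$ with $q\nmid M'$ that have a Frobenius element $\sigma\in\Gal_F$ with $f(\varrho(\sigma))\neq0$ have total weight at least $x/(cn)$.
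\end{prop}
\begin{proof}
Let $W$ be the space of functions $\Gal_F\to\QQ_2$ obtained by composing $\varrho$ with a polynomial of degree at most $b$. Its dimension is bounded in terms of $a$ and $b$. The unit ball $W_0$ of the supremum norm is a lattice, stable under left translation by $\Gal_F$ and under conjugation by $\Gal_\QQ$. So the kernel of the translation action on $W_0/2W_0$ is $\Gal_{F'}$ for a Galois extension $F'/\QQ$. This extension is unramified outside $M'$, and $[F':F]$ is bounded in terms of $a$ and $b$.

Scale $f$ so that $f\circ\varrho$ has norm $1$, attained at $\sigma_1\in\Gal_F$. Then $f\circ\varrho$ takes unit values on all of $\Gal_{F'}\sigma_1$. Now apply Lemma~\ref{L:cheb} to $F'$ and $\sigma_1$.
\end{proof}

\section{The integer $D$}\label{S:D}

\subsection{A projective representation}
Let $H$ be the group of $\sigma\in\Gal_\QQ$ for which $\sigma E$ is isogenous to $E$ over $\Qbar$. It contains $\Gal_K$. For $\sigma\in H$ choose an isogeny $\phi_\sigma\colon\sigma E\to E$; it is unique up to $\QQ^\times$ since $E$ is non-CM. Letting $\sigma$ act on $V_\ell(E)$ by $\phi_\sigma\circ\sigma$, we obtain a continuous homomorphism
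\[
r_\ell\colon H\to\PGL_2(\QQ_\ell)
\]
that agrees on $\Gal_K$ with the projectivization of $\rho_\ell$. For $g\in\PGL_2$ put $t(g)=\tr(g)^2/\det(g)$. Thus $t(g)=u+2+u^{-1}=1+\tr\Ad(g)$, where $u^{\pm1}$ are the ratios of the eigenvalues of $g$.

\begin{lemma}\label{L:frob}
Let $\sigma\in H$ be a Frobenius element at $q\nmid M$. There is an integer $0\leq a(\sigma)\leq4q$ such that $t(r_\ell(\sigma))=a(\sigma)/q$ for all $\ell\neq q$. For a given $q$, at most $d$ values $a(\sigma)$ occur.
\end{lemma}
\begin{proof}
Let $\widetilde E$ be the reduction of $E$ at the place of $\sigma$. The map $\phi_\sigma\circ\sigma$ reduces to an endomorphism $\alpha$ of $\widetilde E$, namely the $q$-power Frobenius isogeny followed by the reduction of $\phi_\sigma$. So $t(r_\ell(\sigma))=\tr(\alpha)^2/\deg\alpha$ is a rational number in $[0,4]$ that does not depend on $\ell$. Choose $e\geq1$ with $\sigma^e\in\Gal_K$. The eigenvalue ratio $u$ of $\alpha$ satisfies $u^e=\pi/\pi'$, where the eigenvalues $\pi,\pi'$ of $\rho_\ell(\sigma^e)$ are algebraic integers with product $q^e$. Hence $qu^{\pm1}$ are algebraic integers, and so is $q(u+2+u^{-1})$.

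The inertia groups over $q$ lie in $\Gal_K$ and are killed by $r_\ell$. So $a(\sigma)$ depends only on the $H$-orbit of the place of $\sigma$, and there are at most $d$ orbits.
\end{proof}

\subsection{Commutators}
For $g,h\in\PGL_2$ define
\[
\delta(g,h)=\tr(ghg^{-1}h^{-1})-2=-\det(gh-hg)/\det(gh).
\]
Write $[x,y]$ for the determinant of two vectors. If $g$ has independent eigenvectors $x_1,x_2$ and eigenvalue ratio $u$, then a computation in this basis gives, for $w\in\GL_2$,
\begin{equation}\label{E:delta}
\delta(g,wgw^{-1})=\frac{(u-1)^4}{u^2}\cdot\frac{\prod_{i,j}[x_i,wx_j]}{\det(w)^2\,[x_1,x_2]^4}.
\end{equation}
Put $m=960\cdot d!$ and define
\[
n_\ell=\min_{\sigma,\tau\in H}v\big(\delta(r_\ell(\sigma)^m,r_\ell(\tau)^m)\big),\qquad D=\prod_\ell\ell^{n_\ell},\qquad S=\{\ell:n_\ell>0\}.
\]
Since $\sigma^{d!}\in\Gal_K$, the element $r_\ell(\sigma)^m$ is represented by the $960$-th power of an element of $\rho_\ell(\Gal_K)$. So $n_\ell\geq0$. The exponent of $\GL_2(\ZZ/60\ZZ)$ divides $960$, so $n_\ell\geq4$ for $\ell\leq5$. An upper and a lower unipotent matrix with off-diagonal entries $a$ and $b$ have $\delta=a^2b^2$. Serre's theorem therefore shows that each $n_\ell$ is a finite integer and that $S$ is finite.

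The following will be proved in \S\ref{S:level}.

\begin{prop}\label{P:level}
The group $\rho_E(\Gal_K)$ contains the kernel of $\SL_2(\Zhat)\to\SL_2(\ZZ/n\ZZ)$ for some $n\leq D^{50}$.
\end{prop}

\subsection{The three types of primes}

\begin{lemma}\label{L:pairs}
Let a group $G$ act on a set, and let $\{x_1,x_2\}$ be a two-element subset that meets each of its translates. Then $G$ fixes a point, or $G$ stabilizes $\{x_1,x_2\}$, or the translates are the three two-element subsets of a set $\{x_1,x_2,x_3\}$. In every case the sixth powers in $G$ have a common fixed point.
\end{lemma}
\begin{proof}
Any two translates meet. Suppose there are at least two. If they have a common point, it is unique and hence fixed. Otherwise there are translates $\{a,b\}$ and $\{a,c\}$, and one that omits $a$, which must be $\{b,c\}$. No other pair meets all three.
\end{proof}

Let $k$ be the compositum of the quadratic extensions of $\QQ_\ell$, with ring of integers $\OO$ and maximal ideal $\mathfrak m$. It contains the eigenvalues of every element of $\GL_2(\QQ_\ell)$. For an $\OO$-lattice $\Lambda$ of rank $2$, computing brackets in a basis of $\Lambda$, let $\PP(\Lambda/\ell^\nu)$ be the set of primitive vectors modulo the relation $v([x,y])\geq\nu$.

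The compact group $r_\ell(H)$ fixes a vertex or the midpoint of an edge in the tree of $\PGL_2(\QQ_\ell)$, and hence a vertex in the tree over $k$. So we may fix an $\OO$-lattice $\Lambda\subset V_\ell(E)\otimes k$ such that every element of $r_\ell(H)$ is represented in $\GL(\Lambda)$. Since $\det\rho_\ell$ takes unit values, $\Lambda$ is stable under $\rho_\ell(\Gal_K)$.

\begin{prop}\label{P:types}
Let $\ell\in S$ and put $\nu=n_\ell/6$. At least one of the following holds.
\begin{enumerate}
\item[(a)] Every element of $r_\ell(H)$ has eigenvalue ratio $u$ with $u^m\equiv1\pmod{\ell^{\nu/2}}$.
\item[(b)] The group $H$ fixes a point of $\PP(\Lambda/\ell^\nu)$.
\item[(c)] There is a non-trivial character $\varepsilon_\ell\colon H\to\{\pm1\}$, factoring through $r_\ell$, such that $t(r_\ell(\sigma))\equiv0\pmod{\ell^\nu}$ whenever $\varepsilon_\ell(\sigma)=-1$.
\end{enumerate}
\end{prop}
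\begin{proof}
Suppose that (a) fails. Then some $m$-th power $g$ in $r_\ell(H)$ has eigenvalue ratio $u$ with $a:=v(u-1)<n_\ell/12$. Let $x_1,x_2\in\Lambda$ be independent primitive eigenvectors of $g$, and put $e=v([x_1,x_2])$. Let $w\in\GL(\Lambda)$ represent an element of $r_\ell(H)$. Since $wgw^{-1}$ is also an $m$-th power, (\ref{E:delta}) gives
\[
n_\ell\leq4a-4e+\sum_{i,j}v([x_i,wx_j]).
\]
So some $v([x_i,wx_j])$ is at least $n_\ell/4-a+e\geq\nu+e$. Lemma~\ref{L:pairs} therefore applies to the distinct points $x_1,x_2$ of $\PP(\Lambda/\ell^{\nu+e})$.

A fixed point gives (b). If there is none and $\{x_1,x_2\}$ is stable, let $\varepsilon_\ell$ be the sign of the action on this pair. When $w$ swaps the two points,
\[
\tr(w)[x_1,x_2]=[wx_1,x_2]+[x_1,wx_2]\equiv0\pmod{\ell^{\nu+e}},
\]
which gives (c).

In the last case of the lemma we have $v([x_1,x_3])=v([x_2,x_3])=e$, so $x_3$ is a combination of $x_1$ and $x_2$ with unit coefficients. Then $v([gx_3,x_3])=a+e<\nu+e$. This is impossible, because $g$ is a sixth power and so fixes the class of $x_3$.
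\end{proof}

For each $\ell\in S$ we choose one alternative that holds, and call it the \emph{type} of $\ell$.

\section{Proof of Proposition~\ref{P:level}}\label{S:level}

Put $G=\rho_E(\Gal_K)$ and $G_\ell=\rho_\ell(\Gal_K)\subseteq\GL_2(\ZZ_\ell)$. We view each $\SL_2(\ZZ_\ell)$ as a subgroup of $\GL_2(\Zhat)$.

\medskip\noindent$\bullet$
First take $\ell\notin S$, so $\ell\geq7$. A subgroup of $\GL_2(\FF_\ell)$ not containing $\SL_2(\FF_\ell)$ lies in a Borel subgroup or a Cartan normalizer, or has projective image $A_4$, $S_4$ or $A_5$ \cite[\S2]{Ser72}. In each case $\delta$ vanishes on pairs of $60$-th powers. As $n_\ell=0$, the reduction of $G_\ell$ contains $\SL_2(\FF_\ell)$.

The simple group $\PSL_2(\FF_\ell)$ is not a subquotient of $\prod_{\ell'\neq\ell}\GL_2(\ZZ_{\ell'})$. So it occurs in the kernel of the projection of $G$ to this product. By \cite[IV, \S3.4]{Ser68} this kernel contains $\SL_2(\ZZ_\ell)$. Hence
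\begin{equation}\label{E:good}
\prod_{\ell\notin S}\SL_2(\ZZ_\ell)\subseteq G.
\end{equation}

\noindent$\bullet$
Now take $\ell\in S$. There are $960$-th powers $g,h$ in $G_\ell$ with $v(\delta(g,h))=n_\ell$. Let $\alpha^{\pm1}$ be the eigenvalues of their commutator $c$. Then $(\alpha-1)^2=\alpha\,\delta(g,h)$, so
\[
v(\alpha-1)=n_\ell/2>1/(\ell-1).
\]
Let $x_1,x_2\in\OO^2$ be primitive eigenvectors of $c$ for $\alpha$ and $\alpha^{-1}$. They are proportional modulo $[x_1,x_2]$, so $v([x_1,x_2])\leq v(\alpha-\alpha^{-1})\leq n_\ell$. They thus define distinct points of $\PP(\OO^2/\ell^{n_\ell+1})$. The elements $g$ and $h$ have no common fixed point in this set, since $v(\delta(g,h))=n_\ell$. By Lemma~\ref{L:pairs}, some $w\in G_\ell$ satisfies $v([x_i,wx_j])<n_\ell+1$ for all $i,j$.

Put $z_1=c^{\ell^2}$, $z_2=wz_1w^{-1}$ and $z_3=(z_1z_2)^{-1}$. These lie in $\SL_2(\ZZ_\ell)$ and are congruent to $I$ modulo $\ell^2$, since $c$ is unipotent modulo $\ell$. The eigenvalue ratio $u$ of $z_1$ satisfies $v(u-1)\leq n_\ell/2+3$. So (\ref{E:delta}) gives
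\[
v(\delta(z_1,z_2))\leq b:=6n_\ell+16.
\]
The logarithm $X_i\in\ell^2\mathfrak{sl}_2(\ZZ_\ell)$ of $z_i$ is a unit multiple of $Z_i=(z_i-z_i^{-1})/2=z_i-\tr(z_i)/2$. On $\mathfrak{sl}_2(\ZZ_\ell)$ the form $\tr(XYZ)$ is the determinant in the standard basis, and
\[
2\tr(Z_1Z_2Z_3)=\tr(z_1z_2z_3)-\tr(z_2z_1z_3)=-\delta(z_1,z_2).
\]
Therefore the $\ZZ_\ell$-span of the $X_i$ contains $\ell^b\mathfrak{sl}_2(\ZZ_\ell)$.

The $z_i$ lift to the commutator subgroup of $G$. By (\ref{E:good}), they lift to elements of $G\cap\prod_{\ell'\in S}\SL_2(\ZZ_{\ell'})$. Let $R=\prod_{\ell'\in S}|\SL_2(\FF_{\ell'})|\leq D^3$. The $R$-th power of such a lift lies in a product of pro-$\ell'$ groups, so each of its components lies in the closed subgroup that it generates. Thus $z_i^R\in G$.

Put $b'=b+v(R)$, and take $j\geq2b'$ and $Y\in\mathfrak{sl}_2(\ZZ_\ell)$. We can write $\ell^jY=\sum_is_iRX_i$ with $s_i\in\ell^{j-b'}\ZZ_\ell$, and then
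\[
\prod_iz_i^{Rs_i}\equiv I+\ell^jY\pmod{\ell^{j+1}}.
\]
By successive approximation, $G$ contains the principal congruence subgroup of $\SL_2(\ZZ_\ell)$ of level $\ell^{2b'}$. We may therefore take $n=\prod_{\ell\in S}\ell^{2b'}\leq D^{44}R^2\leq D^{50}$. \qed

\section{The character $\lambda$}\label{S:lambda}

Fix $\ell\in S$ of type (b), and put $\mu=n_\ell/12$. Let $x\in\Lambda$ be a primitive vector whose class in $\PP(\Lambda/\ell^{2\mu})$ is fixed by $H$. If $w\in\GL(\Lambda)$ represents $r_\ell(\sigma)$, then $wx\equiv\theta_wx\pmod{\ell^{2\mu}}$ for a unit $\theta_w$. Since $\theta_w$ is a root of the characteristic polynomial of $w$ modulo $\ell^{2\mu}$, it is congruent modulo $\ell^\mu$ to an eigenvalue of $w$. We obtain characters
\[
\psi\colon H\to(\OO/\ell^\mu)^\times,\ \ \sigma\mapsto\theta_w^2/\det w,\qquad
\theta\colon\Gal_K\to(\OO/\ell^\mu)^\times,\ \ \sigma\mapsto\theta_{\rho_\ell(\sigma)}.
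\]
The value $\psi(\sigma)$ is the reduction of one of the eigenvalue ratios of $r_\ell(\sigma)$. On $\Gal_K$ we have $\psi=\theta^2\chi^{-1}$, where $\chi$ is the $\ell$-adic cyclotomic character.

Let $\lambda\colon\Gal_\QQ\to(\OO/\ell^\mu)^\times$ be the composite of $\theta$ with the transfer $\Gal_\QQ\to\Gal_K^{\rm ab}$. In terms of class field theory, $\lambda$ is the restriction of $\theta$ to the id\`eles of $\QQ$. Inertia away from $\ell$ acts on $V_\ell(E)$ with twelfth roots of unity as eigenvalues. So $\theta^{12}$ and $\lambda^{12}$ are unramified at the finite places not over $\ell$. By the Kronecker--Weber theorem, $\lambda^{12}$ factors through $\chi$.

\begin{lemma}\label{L:tame}
There is an integer $0\leq s\leq192d$ such that $\lambda^{192}\equiv\chi^s\pmod{\mathfrak m}$.
\end{lemma}
\begin{proof}
We work modulo $\mathfrak m$, so that $\theta$ is a constituent of $E[\ell]\otimes\overline\FF_\ell$. It suffices to compare the two sides on $\rec_{\QQ_\ell}(z)$ for $z\in\ZZ_\ell^\times$, where $\rec$ is the local reciprocity map. We have $\chi(\rec_{\QQ_\ell}z)=z^{-1}$ and $\lambda(\rec_{\QQ_\ell}z)=\prod_{\mathfrak l\mid\ell}\theta(\rec_{K_{\mathfrak l}}z)$.

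Fix $\mathfrak l$. Adjoin $E[3]$ to $K_{\mathfrak l}$ (or $E[4]$ if $\ell=3$) and then make an unramified extension. This gives $F/K_{\mathfrak l}$ of degree $192$ over which $E$ is semistable and whose absolute residue degree $f$ is even. Let $e$ be the absolute ramification index of $F$, and let $\omega$ be a fundamental character of level $2$. On the inertia group of $F$ we have $\theta=\omega^{a+\ell b}$ with $0\leq a,b\leq e$. This follows from \cite[Corollaire 3.4.4]{Ray} for good reduction, and from the Tate curve otherwise. By \cite[\S1.5]{Ser72} we have $\omega(\rec_Fz)=z^{-f/2}$, and so
\[
\theta(\rec_{K_{\mathfrak l}}z)^{192}=\theta(\rec_Fz)=z^{-(a+b)f/2}.
\]
Since $0\leq(a+b)f/2\leq192[K_{\mathfrak l}:\QQ_\ell]$, the lemma follows by multiplying over $\mathfrak l$.
\end{proof}

The next lemma is a quantitative version of Tate's argument with normalized traces \cite[\S3]{Tat}. What matters is that the losses do not depend on $\ell$.

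\begin{lemma}\label{L:tate}
Suppose $\mu>6$. Let $\eta\colon\ZZ_\ell^\times\to(\OO/\ell^\mu)^\times$ be a continuous character. Suppose that some $y\in\CC_\ell^\times$ satisfies $\sigma(y)/y\equiv\eta(\chi(\sigma))\pmod{\ell^\mu}$ for all $\sigma\in\Gal_k$. Then $\eta\equiv1\pmod{\ell^{\mu-5}}$ on $1+\ell^6\ZZ_\ell$.
\end{lemma}
\begin{proof}
The ramification index of $k$ is $2$ for odd $\ell$ and $4$ for $\ell=2$, and its different has valuation at most $2$. The values of $\eta$ on $1+\ell^3\ZZ_\ell$ are congruent to $1$ modulo $\mathfrak m$. Taking $\ell^3$-th powers shows that $\eta\equiv1\pmod{\ell^2}$ on $1+\ell^6\ZZ_\ell$.

Let $k_j=k(\zeta_{\ell^j})$ and $k_\infty=\bigcup_jk_j$. The group $\chi(\Gal_k)$ contains the squares of $\ZZ_\ell^\times$, so $\Gal(k_\infty/k_j)=1+\ell^j\ZZ_\ell$ for $j\geq3$. For such $j$, let $R_j\colon k_\infty\to k_j$ be the normalized trace. It is $k$-linear, commutes with $\Gal_k$, and sends each $\ell$-power root of unity to itself or to $0$. Using a $\ZZ_\ell$-basis of $\OO$ and its dual basis, we see that the integers of $k_i$ lie in $\ell^{-2}\OO[\zeta_{\ell^i}]$ for all $i$. It follows that $v(R_jz)\geq v(z)-3$ for all $z\in k_\infty$.

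For $\sigma\in\Gal_{k_\infty}$ we have $v(\sigma y-y)\geq v(y)+\mu$. Ax's theorem \cite{Ax}, whose constant $\ell/(\ell-1)^2$ is at most $2$, gives $y'\in k_\infty$ with $v(y'-y)\geq v(y)+\mu-2$. Put $y_j=R_jy'$. Lifting the values of $\eta$ to $\OO$, we have
\begin{equation}\label{E:yj}
v\big(\sigma y_j-\eta(\chi(\sigma))y_j\big)\geq v(y)+\mu-5\qquad(\sigma\in\Gal_k).
\end{equation}
For large $j$ we have $y_j=y'$, and so $v(y_j)=v(y)$. For $j>6$ we have $y_{j-1}=\ell^{-1}\sum_\sigma\sigma y_j$, a sum over $\ell$ elements of $\Gal_{k_{j-1}}$, each with $\eta(\chi(\sigma))\equiv1\pmod{\ell^2}$. By (\ref{E:yj}), $y_{j-1}$ is a unit multiple of $y_j$ plus a term of valuation at least $v(y)+\mu-6>v(y)$. Descending induction gives $v(y_6)=v(y)$. Now apply (\ref{E:yj}) with $j=6$ and $\sigma\in\Gal_{k_6}$.
\end{proof}

\begin{lemma}\label{L:wild}
Suppose $n_\ell\geq120$. There is an integer $0\leq s\leq192d$ such that $\lambda(\sigma)^{192}\equiv\chi(\sigma)^s\pmod{\ell^{n_\ell/24}}$ for all $\sigma\in\Gal_\QQ$ with $\chi(\sigma)\equiv1\pmod{\ell^6}$.
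\end{lemma}
\begin{proof}
Embed $\Qbar$ in $\CC_\ell$, so that $\Gal_k\subseteq\Gal_\QQ$. Let $B$ be the quotient of $\CC_\ell^\times$ by the elements congruent to $1$ modulo $\ell^\mu$. It is a discrete $\Gal_k$-module containing $(\OO/\ell^\mu)^\times$. For $\tau\in\Gal_\QQ$ put $F=k\cdot\tau(K)$, and let $\theta_\tau(\sigma)=\theta(\tau^{-1}\sigma\tau)$ for $\sigma\in\Gal_F$. We claim that $\theta_\tau$ or $\theta_\tau\chi^{-1}$ is trivial in $H^1(\Gal_F,B)$.

Let $\sigma\in\Gal_F$ act on $V_\ell(E)\otimes\CC_\ell$ by $\rho_\ell(\tau^{-1}\sigma\tau)\otimes\sigma$. This action preserves $\Lambda\otimes_\OO\OO_{\CC_\ell}$, and $[\sigma z,\sigma z']=\chi(\sigma)\sigma([z,z'])$. The Hodge--Tate decomposition of $\tau E$ gives a non-zero vector $e_1$ with $\sigma e_1=\chi(\sigma)e_1$. Choose $a\in\CC_\ell^\times$ such that $z=ae_1$ is primitive. Then $\sigma z=\chi(\sigma)(\sigma(a)/a)z$. Put $y=[x,z]$.

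If $v(y)\geq\mu$, then $x\equiv bz\pmod{\ell^\mu}$ for a unit $b$. Applying $\sigma$ gives
\[
\theta_\tau(\sigma)\equiv\chi(\sigma)\,\sigma(ab)/(ab)\pmod{\ell^\mu}.
\]
If $v(y)<\mu$, we compute $[\sigma x,\sigma z]$ in two ways modulo $\ell^{2\mu}$ and divide by $y$. This gives
\[
\theta_\tau(\sigma)\equiv\sigma(y/a)/(y/a)\pmod{\ell^\mu}.
\]
The claim follows.

The character $\lambda$ is the corestriction of $\theta$. By the double coset formula, its restriction to $\Gal_k$ is the product of the corestrictions of the $\theta_\tau$, for $\tau\in\Gal_k\backslash\Gal_\QQ/\Gal_K$. The corestriction of $\chi$ from $F$ to $k$ is $\chi^{[F:k]}$, and these degrees add up to $d$. So $\lambda\chi^{-s_0}$ is trivial in $H^1(\Gal_k,B)$ for some $0\leq s_0\leq d$.

The character $(\lambda\chi^{-s_0})^{12}$ factors through $\chi$, so Lemma~\ref{L:tate} applies to it. Since $\mu\geq10$, we have $\mu-5\geq n_\ell/24$. Take $s=192s_0$.
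\end{proof}

\section{Proof of Theorem~\ref{T:main}}

In this section $C$ and $A$ denote effective positive constants that depend only on $d$ and the fixed number $\kappa$; they may change from line to line. Put $P=\prod_{\ell\in S}\ell$. Write $D=D_1D_2$, where $D_1$ is the part of $D$ supported on the primes of type (c).

\subsection{Primes of type (c)}
Let $\ell$ have type (c). The representation
\[
\varrho=\Ind_H^{\Gal_\QQ}(\Ad r_2\oplus\varepsilon_\ell\oplus1)
\]
has dimension at most $5d$ and is unramified outside $MP$. Consider the function on $\Gal_\QQ$ that equals $(1-\varepsilon_\ell(\sigma))\,t(r_2(\sigma))$ on $H$ and vanishes elsewhere. It is a quadratic polynomial in the first diagonal block of $\varrho(\sigma)$, since that block is zero for $\sigma\notin H$. It is not identically zero, because $r_2$ maps the coset $\varepsilon_\ell=-1$ onto an open subset of $\PGL_2(\QQ_2)$.

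Apply Proposition~\ref{P:FS} with $F=\QQ$ and $x=C(\log MP)^\kappa$. We obtain a set $Q_\ell$ of primes $q\leq x$, coprime to $MP$ and of total weight at least $x/C$. Each $q\in Q_\ell$ has a Frobenius element $\sigma\in H$ with $\varepsilon_\ell(\sigma)=-1$ and $a(\sigma)\neq0$. By Lemma~\ref{L:frob} and Proposition~\ref{P:types}(c), the integer $a(\sigma)$ has $\ell$-adic valuation at least $n_\ell/6$.

For a fixed $q\leq x$, the product of the distinct non-zero values $a(\sigma)$ is at most $(4x)^d$. Hence
\[
\sum_{\ell\,:\,q\in Q_\ell}n_\ell\log\ell\leq6d\log(4x).
\]
Summing over $q$ with weights gives $(x/C)\log D_1\leq12dx\log(4x)$. Therefore
\begin{equation}\label{E:D1}
D_1\leq C(\log MP)^A.
\end{equation}

\subsection{Primes of type (a) or (b)}
Let $K'$ be the Galois closure of $K/\QQ$, and let $\tau_1,\ldots,\tau_r$ represent $\Gal_\QQ/H$. Consider the non-zero Laurent polynomial
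\[
\Phi(u_1,\ldots,u_r,z)=\prod_{e\in\{\pm1\}^r}\ \prod_{|j|\leq md}z^{2md}\Big(\prod_{i=1}^ru_i^{e_im}-z^j\Big).
\]
It is invariant under each substitution $u_i\mapsto u_i^{-1}$. So it is a polynomial over $\ZZ$ in $z$ and the $u_i+2+u_i^{-1}$.

Let $\sigma\in\Gal_{K'}$ be a Frobenius element at $q\nmid MP$. Let $u_i$ be the eigenvalue ratio of $\rho_\ell(\tau_i^{-1}\sigma\tau_i)$; up to inversion it is an algebraic number independent of $\ell\neq q$. The conjugates of $u_i$ have absolute value $1$, and $qu_i^{\pm1}$ are algebraic integers. So
\[
\Phi_\sigma:=\Phi(u_1,\ldots,u_r,q)
\]
is a rational integer with $|\Phi_\sigma|\leq q^A$, and each factor in its definition is an algebraic integer.

\begin{lemma}\label{L:divides}
Let $\ell$ have type \textup{(a)} or \textup{(b)}. Then $\ell$ divides $\Phi_\sigma$. If $q\equiv1\pmod{\ell^6}$, then $v(\Phi_\sigma)\geq n_\ell/120$.
\end{lemma}
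\begin{proof}
For type (a), every factor with $j=0$ has valuation at least $n_\ell/12$.

Suppose that $\ell$ has type (b). Since $\sigma\in\Gal_{K'}$, its transfer is $\prod_\tau\tau^{-1}\sigma\tau$, where $\tau$ runs over $\Gal_\QQ/\Gal_K$. Since $\psi$ is a character of $H$, the value $\psi(\tau^{-1}\sigma\tau)$ depends only on $\tau H$. So for some signs $e_i$,
\[
\lambda(\sigma)^2q^{-d}=\prod_{i=1}^r\psi(\tau_i^{-1}\sigma\tau_i)^{d/r}\equiv\prod_{i=1}^ru_i^{e_id/r}\pmod{\ell^{n_\ell/12}}.
\]
Raise this to the power $mr/d$, which is a multiple of $96$. By Lemma~\ref{L:tame},
\[
\prod_{i=1}^ru_i^{e_im}\equiv q^j\pmod{\mathfrak m},\qquad j=(s-96d)\frac{mr}{96d},
\]
and $|j|\leq md$. Thus $\ell$ divides $\Phi_\sigma$. This also proves the second assertion when $n_\ell<120$. If $n_\ell\geq120$ and $q\equiv1\pmod{\ell^6}$, then Lemma~\ref{L:wild} gives a congruence of the same form modulo $\ell^{n_\ell/24}$.
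\end{proof}

\begin{lemma}\label{L:nonzero}
Let $F\supseteq K'$ be Galois over $\QQ$ of degree $n$ and unramified outside $MP$. There is a prime $q\nmid MP$ with $q\leq C(n\log(nMP))^\kappa$ that has a Frobenius element $\sigma\in\Gal_F$ with $\Phi_\sigma\neq0$.
\end{lemma}
\begin{proof}
By the definition of $H$, the non-CM curves $\tau_iE$ are pairwise non-isogenous over $\Qbar$. By theorems of Serre \cite[\S6]{Ser72}, Ribet \cite[\S3]{Rib75} and Faltings \cite{Fal}, the image of $\Gal_F$ on the product of their $2$-adic Tate modules is open in
\[
\{(g_1,\ldots,g_r)\in\GL_2(\ZZ_2)^r:\det g_1=\cdots=\det g_r\}.
\]
So $t(g_1),\ldots,t(g_r)$ and $\det g_1$ satisfy no polynomial relation on this image. In $\Phi$, substitute $\tr(g_i)^2/\det g_1$ for $u_i+2+u_i^{-1}$ and $\det g_1$ for $z$, and clear denominators. We get a polynomial, of degree bounded in terms of $d$, that is not identically zero on the image. On $\Gal_F$ the $g_i$ are diagonal blocks of $\Ind_{\Gal_K}^{\Gal_\QQ}\rho_2$, so Proposition~\ref{P:FS} applies.
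\end{proof}

\subsection{Conclusion}
We use Lemma~\ref{L:nonzero} twice. First take $F=K'$. By Lemma~\ref{L:divides}, the product of the primes dividing $D_2$ is at most $|\Phi_\sigma|\leq C(\log MP)^A$. Together with (\ref{E:D1}), this gives $P\leq C(\log MP)^A$. If $P\geq M$, this inequality bounds $P$ in terms of $d$. If $P<M$, then $\log MP\leq2\log M$. In both cases,
\[
P\leq C(\log M)^A\qquad\text{and}\qquad D_1\leq C(\log M)^A.
\]

Now take $F=K'(\zeta_{P^6})$, whose degree is at most $d!\,P^6\leq C(\log M)^A$. We obtain a prime $q\leq C(\log M)^A$ with $q\equiv1\pmod{P^6}$ and $\Phi_\sigma\neq0$. By Lemma~\ref{L:divides},
\[
D_2\leq|\Phi_\sigma|^{120}\leq C(\log M)^A.
\]

Hence $D\leq C(\log M)^A$, and Proposition~\ref{P:level} gives the second assertion of Theorem~\ref{T:main}. Finally, $\det\rho_E$ is the cyclotomic character, so its image has index at most $d$ in $\Zhat^\times$. Therefore
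\[
[\GL_2(\Zhat):\rho_E(\Gal_K)]\leq d\,D^{150}\leq C(\log M)^A. \qquad\qed
\]

\end{document}
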